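\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{{\mathbb R}^3}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ld}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Gm}{\Gamma}
\newcommand{\Og}{\Omega}
\newcommand{\one}{{\bf 1}}
\newcommand{\ls}{\lesssim}

\title{\Large Finite time blow-up of anisotropic solutions of the spatially homogeneous Boltzmann equation for Bose-Einstein particles with general and balanced potentials}
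\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the spatially homogeneous Boltzmann equation for Bose-Einstein particles with the weak-coupling collision kernel, without assuming isotropy. For sufficiently balanced potentials, bounded isotropic solutions are known to be global at every temperature. We prove that this fails for anisotropic solutions. For every nonzero balanced potential, and for every nonzero potential with a bounded H\"older continuous Fourier transform, there are bounded, compactly supported initial data, smooth except at four points, whose unique bounded solution blows up in finite time. Data which blow up before any prescribed time are dense among the densities of finite mass and energy. The singularity forms at the four vertices of a square in velocity space and carries no mass at the blow-up time. It is driven by collisions with small momentum transfer between particles whose relative speed is of order one.
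\end{abstract}

\section{Introduction}

A space homogeneous dilute gas of bosons with velocity density $f=f(v,t)\ge0$ is governed by the equation of Nordheim \cite{Nordheim} and Uehling and Uhlenbeck \cite{UU},
\begin{equation}\label{Eq}
\partial_tf=Q(f):=\int_{\bR\times{\mathbb S}^2}B(v-v_*,\omega)\big(f'f_*'(1+f+f_*)-ff_*(1+f'+f_*')\big)\dd\omega\dd v_* .
\end{equation}
Here $f_*,f',f_*'$ are the values of $f$ at $v_*$ and at
$$v'=v-((v-v_*)\cdot\omega)\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\omega .$$
We take
\begin{equation}\label{kernel}
B(v-v_*,\omega)=\frac1{(4\pi)^2}|(v-v_*)\cdot\omega|\,\Phi(|v-v'|,|v-v_*'|),
\end{equation}
where $\Phi\ge0$ is a bounded symmetric Borel function. The weak-coupling limit \cite{BPCE,ESY} for a real central potential $\phi$ leads to
\begin{equation}\label{kernel2}
\Phi(r_1,r_2)=\big(\widehat\phi(r_1)+\widehat\phi(r_2)\big)^2 .
\end{equation}
The case $\Phi\equiv1$ is the hard sphere model.

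Isotropic solutions exist globally as measures \cite{Lu2004}, and whether they become singular depends on the size of $\Phi$ near the origin. For hard spheres, blow-up and condensation in finite time were proved by Escobedo and Vel\'azquez \cite{EV} and by Lu \cite{Lu2013,Lu2014}. Condensation still occurs if $\widehat\phi(r)$ vanishes like $r^\eta$ with $\eta<1$, see Cai and Lu \cite{CL1,CL2} and Luo and Liu \cite{LL}. The opposite case was discovered by Cai \cite{Cai}. There $\phi$ is called \emph{balanced} if $\widehat\phi$ is continuous and
\begin{equation}\label{bal}
0\le\widehat\phi(r)\le b_0\frac{r^\eta}{1+r^\eta},\qquad \widehat\phi(ar)\le k(a)\widehat\phi(r)\qquad(r>0,\ 1<a\le\sqrt2)
\end{equation}
for some $b_0>0$, $\eta\ge1$ and $k\in C^1([1,\sqrt2])$ with $k(1)=1$. An example is the delta function minus the Yukawa potential, for which $\widehat\phi(r)=r^2/(1+r^2)$.

\begin{theorem}[\cite{Cai}]\label{thmCai}
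Let $\phi$ be balanced. A conservative isotropic measure solution which has no atom at $v=0$ initially never acquires one. If $\eta\ge3/2$, every bounded isotropic datum $f_0$ of finite mass and energy has a global solution, and $\|f(t)\|_{L^\infty}$ is bounded in terms of $t$, $\|f_0\|_{L^\infty}$, the mass and the energy.
\end{theorem}

Much less is known without isotropy. Bounded solutions exist locally in time (Briant and Einav \cite{BE}). They are global for small data (Li and Lu \cite{LiLu}) and for data near equilibrium; see the account in \cite{CL2}. The basic question is whether there is a global theory for large anisotropic data. In view of Theorem \ref{thmCai}, balanced potentials are the natural candidates, because they switch off the low energy collisions that produce isotropic singularities. We show that in the class of bounded solutions the answer is negative, for balanced and unbalanced potentials alike.

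We write $\la v\ra=(1+|v|^2)^{1/2}$ and $\|f\|_{L^1_l}=\int\la v\ra^l|f|\dd v$.

\begin{definition}
Let $I=[0,T)$ or $[0,T]$. A measurable function $f\ge0$ on $\bR\times I$ is a bounded solution of Eq.\eqref{Eq} on $I$ with datum $f_0$ if $\|f(t)\|_{L^\infty}+\|f(t)\|_{L^1_3}$ is bounded on compact subsets of $I$, and $f(t)=f_0+\int_0^tQ(f(\tau))\dd\tau$ a.e. for every $t\in I$.
\end{definition}

Our only further hypothesis concerns the behavior of $\Phi$ at one point.

\begin{assumption}\label{assp}
The kernel $B$ is given by \eqref{kernel}, and there are $d,\alpha,C>0$ such that
$$\Phi(0,d)>0,\qquad|\Phi(r_1,r_2)-\Phi(0,d)|\le C(r_1+|r_2-d|)^\alpha\qquad\forall\,r_1,r_2\ge0 .$$
\end{assumption}

The function \eqref{kernel2} satisfies Assumption \ref{assp} whenever $\widehat\phi\not\equiv0$ is bounded and H\"older continuous, because $\widehat\phi(0)+\widehat\phi(d)$ cannot vanish for all $d>0$. This covers hard spheres and all nonzero $\phi$ with $(1+|x|)^\alpha\phi\in L^1(\bR)$ for some $\alpha>0$. The assumption also holds for \emph{every nonzero balanced potential}. Indeed, in \eqref{bal} we have $k(a)\le a^C$ for some $C$. So $r^{-C}\widehat\phi(r)$ is non-increasing, and $\widehat\phi$ is differentiable at some $d$ with $\widehat\phi(d)>0$.

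\medskip
{\bf Main Results.}

\begin{theorem}\label{main}
Suppose that $B$ satisfies Assumption \ref{assp}. Let $g$ be a Borel function with $0\le g(v)\le Ke^{-\beta|v|^2}$ for some $K,\beta>0$. Let $p_0,\dots,p_3$ be the vertices of any square of side $d$ in $\bR$, and let $\delta_0>0$. Then there are a bounded function $f_0\ge g$ and a time $0<T^*<\delta_0$ with the following properties.

{\rm(i)} The function $f_0-g$ belongs to $H^1(\bR)\cap C^\infty(\bR\setminus\{p_0,\dots,p_3\})$, it is supported within distance $\delta_0$ of the vertices, and $\|f_0-g\|_{L^{4/3}}<\delta_0$.

{\rm(ii)} Eq.\eqref{Eq} has a unique bounded solution $f$ on $[0,T^*)$ with datum $f_0$. It conserves mass, momentum and energy, and for every $i$ and every $r>0$
\begin{equation}\label{blow}
\lim_{t\uparrow T^*}\int_{|v-p_i|<r}f(v,t)^{3/2}\dd v=\infty .
\end{equation}
In particular $\|f(t)\|_{L^\infty}\to\infty$, and there is no bounded solution on $[0,T^*]$ with datum $f_0$.

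{\rm(iii)} Uniformly for $t<T^*$, $f(t)$ is bounded in $L^{4/3}(\bR)$, and it is bounded by a Gaussian outside any neighborhood of the vertices.
\end{theorem}

\begin{corollary}\label{cor}
Suppose that $B$ satisfies Assumption \ref{assp}, and let $\delta_0>0$.

{\rm(a)} The bounded data whose solutions blow up before time $\delta_0$ are dense in the nonnegative cone of $L^1_2(\bR)$.

{\rm(b)} There are uniformly bounded data $0\le f^k_0\in C_c^\infty(\bR)$, supported in a fixed ball, and times $t_k<\delta_0$, such that the corresponding bounded solutions satisfy $\|f^k(t_k)\|_{L^\infty}\to\infty$.
\end{corollary}

\begin{remark}
One may take $g=0$, or a Bose-Einstein equilibrium of arbitrarily high temperature. The quantity $\sup_v\int f(w,t)|v-w|^{-1}\dd w$ stays bounded up to $T^*$, see \eqref{Newton} and \eqref{P3}. Its isotropic counterpart $\int f(w,t)|w|^{-1}\dd w$ controls the $L^\infty$ norm of isotropic solutions \cite{Lu2014,Cai}. So even for hard spheres the singularity differs from the isotropic one.

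The datum $f_0$ is discontinuous at the four vertices. We do not decide whether a smooth datum can blow up for a balanced potential; for smooth data we only obtain Corollary \ref{cor}(b). Nor do we study unbounded continuations beyond $T^*$.
\end{remark}

{\bf Idea of the Proof.} Take $d=1$, $p_0=0$ and $p_1=(0,0,1)$. Near $p_0$ put a packet of density $h^{-3/2}$ in a box with sides $h^{1/2},h^{2/3},h$. Near $p_1$ put a packet of the same shape, turned by a right angle, at the much larger scale $k=h^{1/2}$. For $w$ in the first packet and $u$ in the second, $w\cdot u$ is of size $h$, and so is the product of the two masses. Stimulated collisions of such pairs therefore amplify $f$ near $p_0$ at a rate of order one. In particular they amplify all smaller packets at $p_0$, which then amplify still smaller ones at a higher rate. The mass of the second packet far exceeds that of the first, so the second packet is hardly changed. The process takes place along all four sides of the square, and each vertex produces the large packets needed at the preceding one.

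That induced scattering can steepen a spectrum was observed by Zel'dovich and Levich \cite{ZL}. Blow-up through infinitely many nested pieces, each amplified by the larger ones, was constructed for the Euler equations by C\'ordoba, Mart\'\i nez-Zoroa and Zheng \cite{CMZ}; see also Tao \cite{Tao}. We borrow this general scheme, but no estimates, from those works.

In Section 2 we give the local theory. In Section 3 we estimate the collision integrals of functions which are singular at the vertices. In Section 4 we define a family of initial data and reduce the equation to a chain of differential inequalities. In Section 5 we select the datum by a fixed point argument and prove Theorem \ref{main} and Corollary \ref{cor}.

\section{Local Existence, Uniqueness and Stability}

The methods of this section are standard. We use Carleman's variables \cite{Carleman}, namely $v'=v+a$, $v_*'=v+b$, $v_*=v+a+b$. In these variables
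$$|(v-v_*)\cdot\omega|\dd\omega\dd v_*=2\dd\mu,\qquad{\rm d}\mu:=\delta(a\cdot b)\dd a\dd b .$$
Eq.\eqref{Eq} is invariant under rigid motions, and $f(d\,v,t)$ solves it with $d^4\Phi(d\,r_1,d\,r_2)$ in place of $\Phi$. So we may assume that $d=1$ and
$$p_0=0,\quad p_1=e_3,\quad p_2=e_3-e_1,\quad p_3=-e_1 .$$
Indices of vertices are read modulo 4. We absorb the factor $2/(4\pi)^2$ into $\Phi$. Then $Q(f)=fA[f]+S[f]$, where
$$A[f]=\int\Phi(|a|,|b|)\,(f'f_*'-2f'f_*-f_*)\dd\mu,\qquad S[f]=\int\Phi(|a|,|b|)\,f'f_*'(1+f_*)\dd\mu .$$
With $\Theta(v,t)=\int_0^tA[f(\tau)](v)\dd\tau$, Duhamel's formula reads
\begin{equation}\label{Duh}
f(v,t)=f_0(v)e^{\Theta(v,t)}+\int_0^te^{\Theta(v,t)-\Theta(v,\tau)}S[f(\tau)](v)\dd\tau .
\end{equation}
For $\nu\in\{0,1\}$ put
$$I_\nu(F,G)(v)=\iint\delta(\psi_\nu)F(w)G(u)\dd w\dd u,\qquad\psi_\nu=(w-v)\cdot(u-v)-\nu|w-v|^2 .$$
Thus $I_0(F,G)=I_0(G,F)=\int F'G_*'\dd\mu$ and $I_1(F,G)=\int F'G_*\dd\mu=\int F_*'G_*\dd\mu$. Let
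$$M_t(v)=e^{-\beta(2-t)\la v\ra^2}\quad(0\le t\le1),\qquad M=M_1,\qquad\|F\|_t=\sup_v|F(v)|/M_t(v).$$
After changing $K$ and $\beta$ we have $g\le KM_0$ and $K\ge1$. Note that
\begin{equation}\label{Gauss}
M_t(v')M_t(v_*')=M_t(v)M_t(v_*),\qquad\la v\ra M_\tau\le C(t-\tau)^{-1/2}M_t\quad(\tau<t).
\end{equation}
Integration over spheres and over planes gives, for $F\ge0$,
\begin{equation}\label{basic}
I_1(1,F)(v)=\pi\int|v-u|F(u)\dd u,\qquad I_\nu(F,M)(v)\le C\int\frac{F(w)}{|v-w|}\dd w .
\end{equation}

\begin{proposition}\label{local}
Let $f_0\ge0$ be a Borel function with $\|f_0\|_0<\infty$.

{\rm(a)} There are $T^*\in(0,1]$ and a bounded solution $f$ on $[0,T^*)$ such that $\|f(t)\|_t$ is locally bounded, and tends to infinity as $t\uparrow T^*$ if $T^*<1$. This solution conserves mass, momentum and energy, and it satisfies \eqref{Duh} and
\begin{equation}\label{tcont}
\|f(t)-f(\tau)\|_t\le C_T\sqrt{t-\tau}\qquad(0\le\tau\le t\le T<T^*).
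\end{equation}

{\rm(b)} Every bounded solution with datum $f_0$ equals $f$ a.e. as long as both are defined.

{\rm(c)} Let $f_0^k\ge0$ and $\sup_k\|f_0^k\|_0<\infty$. Suppose that $(f_0^k-f_0)/M_0\to0$ uniformly outside each neighborhood of the vertices, and let $T<T^*$. Then for large $k$ the solutions $f^k$ exist on $[0,T]$ and are uniformly bounded there, and $f^k\to f$ uniformly on $[0,T]$ outside each neighborhood of the vertices.
\end{proposition}

\begin{proof}
Let $O_r$, $0\le r\le1$, be the union of the open balls of radius $r$ about the vertices. Suppose that $\|F\|_t,\|G\|_t\le\Lambda$ and that $|F-G|\le\varrho M_t$ outside $O_r$. By \eqref{Gauss} and \eqref{basic},
\begin{equation}\label{Lip}
|A[F]|+\frac{|S[F]|}{M_t}\le C_\Lambda\la v\ra,\qquad|A[F]-A[G]|+\frac{|S[F]-S[G]|}{M_t}\le C_\Lambda\la v\ra(\varrho+r).
\end{equation}

(a) By \eqref{Gauss} and \eqref{Lip} with $r=0$, the map $F\mapsto f(t_0)+\int_{t_0}^t(FA[F_+]+S[F_+])\dd\tau$ is a contraction of a ball for the norm $\sup_t\|F(t)\|_t$, on a time interval whose length depends only on $\|f(t_0)\|_{t_0}$. Its fixed point is nonnegative by Duhamel's formula. This gives existence, the alternative at $T^*$, and \eqref{tcont}. The conservation laws follow from the identity
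$$\int\psi\,Q(F)\dd v=\frac12\int BFF_*(1+F'+F_*')(\psi'+\psi_*'-\psi-\psi_*)\dd\omega\dd v_*\dd v,$$
which holds for $F\in L^\infty\cap L^1_3$ and $|\psi|\le\la v\ra^2$.

(b) Let $F$ be another bounded solution. Put $H=F-f$ and $\psi=\la v\ra^2{\rm sign}\,H$. We have
$$FF_*(1+F'+F_*')-ff_*(1+f'+f_*')=(HF_*+fH_*)(1+F'+F_*')+ff_*(H'+H_*').$$
For the first term on the right we use $H(\psi'+\psi_*'-\psi-\psi_*)\le2|H|\la v_*\ra^2$ and its symmetric version. For the second we use $ff_*\le CM'M_*'$ and exchange primed and unprimed velocities. We obtain $\frac{\rm d}{{\rm d}t}\|H\|_{L^1_2}\le C\|H\|_{L^1_2}$ on compact time intervals. Hence $H=0$.

(c) Let $\varrho_k(t)$ be the supremum of $|f^k(t)-f(t)|/M_t$ outside $O_r$, and let $\Lambda$ be large. As long as $t\le T$ and $\|f^k(t)\|_t\le\Lambda$, we have
$$\varrho_k(t)\le\varrho_k(0)+C_\Lambda\int_0^t(t-\tau)^{-1/2}(\varrho_k(\tau)+r)\dd\tau,\qquad\hbox{hence}\qquad\varrho_k(t)\le C_\Lambda(\varrho_k(0)+r).$$
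Take $r$ small and then $k$ large. It follows that $\varrho_k\le1$, and that $A[f^k]\le A[f]+1$ and $S[f^k]\le S[f]+1$ on $O_r$. Using \eqref{Duh} on $O_r$, we get $\|f^k(t)\|_t\le\Lambda_0$ with $\Lambda_0$ independent of $\Lambda$. If we choose $\Lambda\ge2\Lambda_0$, then by (a) this bound persists on $[0,T]$. Finally let $k\to\infty$ and then $r\to0$.
\end{proof}

\section{Collision Integrals near the Vertices of a Square}

From now on the constants in $\ls,\gtrsim,\asymp$ and $O(\cdot)$ depend only on $\Phi,K,\beta$ and on any parameter shown as a subscript. We fix
$$\gamma=\min\{1/200,\ \alpha/2\},\qquad\vep=\gamma/20,\qquad q=3/2+\vep .$$
The rotation $\sigma(v)=e_3+(-v_3,v_2,v_1)$ maps $p_i$ to $p_{i+1}$. Put
$$[v]=\max\{v_1^2,\ |v_2|^{3/2},\ |v_3|\},\qquad\rho_i(v)=[\sigma^{-i}v],\qquad E_i(h)=\{\rho_i\le h\}.$$
We have $[a+b]\le4\max\{[a],[b]\}$. The set $E_i(h)$ is a box centered at $p_i$, of volume $8h^{13/6}$. Its \emph{long axis} has direction $e_1$ for even $i$ and $e_3$ for odd $i$. Let $r_0=10^{-6}$ and
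$$U_i=E_i(r_0),\quad\rho=\min\{r_0,\rho_0,\dots,\rho_3\},\quad\Og=\rho^{-q},\quad\Og_i=\Og\one_{U_i},\quad V=[-\tfrac1{10},\tfrac1{10}]^3 .$$

The first lemma treats the interaction which drives the blow-up. Its second estimate is a rescaled form of the smoothing property of the gain term, cf. \cite{Lions,BD}.

\begin{lemma}\label{L1}
Let $0<h,k\le r_0$, $|F|\le h^{-3/2}\one_{E_0(h)}$ and $|G|\le k^{-3/2}\one_{E_1(k)}$. Put $\kappa=\min\{h/k^2,k^2/h\}$. Then for $\nu=0,1$, $v\in V$ and $r=[v]$,
\begin{align}
|I_\nu(F,G)(v)|&\ls\kappa^\gamma\min\{1,h/r\}^\gamma,\label{size}\\
|I_\nu(F,G)(v)-I_\nu(F,G)(0)|&\ls\kappa^\gamma\min\{1,r/h\}^\gamma.\label{Hold}
\end{align}
\end{lemma}

\begin{proof}
Write $I=I_\nu(F,G)$, $a=w-v$ and $\bar r=\max\{h,v_1^2,|v_2|^{3/2}\}$. Since $\partial\psi_\nu/\partial w_3\ge1/2$,
\begin{equation}\label{s1}
|I(v)|\ls h^{2/3}k^{2/3}h^{-1}=(k^2/h)^{1/3}.
\end{equation}
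The function $\psi_\nu$ is affine in $u$ with gradient $a$. So
$$\int\delta(\psi_\nu)|G|\dd u\ls\frac{k^{2/3}}{\max\{k|a_1|,k^{2/3}|a_2|\}}\le k^{-1/6}|a_1a_2|^{-1/2}.$$
Moreover
\begin{equation}\label{a1a2}
h^{-3/2}\int_{E_0(h)}\frac{{\rm d}w}{|a_1a_2|^{1/2}}\ls\frac{h^{2/3}}{(h^{1/2}+|v_1|)^{1/2}(h^{2/3}+|v_2|)^{1/2}}\le h^{1/12}(h/\bar r)^{1/4}.
\end{equation}
Hence $|I(v)|\ls(h/k^2)^{1/12}(h/\bar r)^{1/4}$. If $\psi_\nu$ vanishes somewhere on $E_0(h)\times E_1(k)$, then
$$|v_3|\ls\bar r+\bar r^{1/2}k+\bar r^{2/3}k^{2/3}\ls\bar r\kappa^{-1/2},$$
and so $\max\{r,h\}\ls\bar r\kappa^{-1/2}$. Together with \eqref{s1} this proves
\begin{equation}\label{s2}
|I(v)|\ls\kappa^{1/12},\qquad|I(v)|\ls\kappa^{-1}\min\{1,h/r\}^{1/10}.
\end{equation}
The geometric mean of these bounds with weights $19/20$ and $1/20$ gives \eqref{size}. In the same way \eqref{Hold} follows once we show that
\begin{equation}\label{s3}
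|I(v)-I(0)|\ls\kappa^{-1}(r/h)^{1/10}\qquad\hbox{for }0<r\le h .
\end{equation}

The marginals of $\delta(\psi_\nu)\dd w\dd u$ are absolutely continuous. By approximation we may therefore assume that $F$ and $G$ are continuous. Let $\widetilde I(\zeta,v)=\iint e^{{\rm i}\zeta\psi_\nu}FG\dd w\dd u$. Fix $v$ and $u_3$, and put $\xi=u-v$. Then $\psi_\nu=\tilde a\cdot\xi$, where $\tilde a=(a_1,a_2,a_3-\nu|a|^2/\xi_3)$. The map $w\mapsto\tilde a$ is injective on $U_0$, with Jacobian in $[1/2,2]$. So $\int e^{{\rm i}\zeta\psi_\nu}F\dd w=H(\zeta\xi)$, where $H$ does not depend on $u_1,u_2$, and $\|H\|_{L^2}\ls\|F\|_{L^2}$ by Plancherel's theorem. The map $(\zeta,u_1,u_2)\mapsto\zeta\xi$ has Jacobian $\zeta^2\xi_3$. By the Cauchy-Schwarz inequality in these three variables,
$$\int_{|\zeta|>\zeta_0}|\widetilde I(\zeta,v)|\dd\zeta\ls\zeta_0^{-1/2}\|F\|_{L^2}\int\|G(\cdot,\cdot,u_3)\|_{L^2}\dd u_3\ls\zeta_0^{-1/2}h^{-5/12}k^{-1/6}\le\kappa^{-1}(h\zeta_0)^{-1/2}.$$
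In particular $I(v)=\frac1{2\pi}\int\widetilde I(\zeta,v)\dd\zeta$.

The difference between the values of $\psi_\nu$ at $v$ and at $0$ is $|v|^2-v\cdot(w+u)$ if $\nu=0$, and $v\cdot(w-u)$ if $\nu=1$. For $r\le h$ both are $O((rh/\kappa)^{1/2})$. Also $\|F\|_{L^1}\|G\|_{L^1}\ls h\kappa^{-1/3}$. Thus
$$\int_{|\zeta|\le\zeta_0}|\widetilde I(\zeta,v)-\widetilde I(\zeta,0)|\dd\zeta\ls\kappa^{-1}(h\zeta_0)^2(r/h)^{1/2}.$$
The choice $h\zeta_0=(h/r)^{1/5}$ gives \eqref{s3}.
\end{proof}

We record some properties of $\Og$. Summation over dyadic scales, together with \eqref{a1a2} (which holds for all $v$), gives
\begin{equation}\label{Newton}
\int_{E_i(k)}\Og_i\dd w\ls k^{2/3-\vep},\qquad\Og_i\in L^{4/3},\qquad\sup_v\int\frac{\Og_i(w)}{|v-w|}\dd w\ls1 .
\end{equation}
Hence, by \eqref{basic},
\begin{equation}\label{mixed}
I_\nu(\Og M,M)\ls1,\qquad I_1(1,\Og M)\ls\la v\ra .
\end{equation}
Next, $\Og_0(w)\le\max\{|w_2|^{3/2},|w_3|\}^{-q}$. This majorant does not depend on $w_1$. It is locally in $L^p$ for some $p>1$, and its integral in $w_3$ is $O(|w_2|^{-3/4-3\vep/2})$. Consequently, if the derivative of a smooth function $\psi$ along the long axis of $U_i$ has modulus $\gtrsim1$ on $U_i$, then for every interval $\mathcal I$ of length $\ls k^{2/3}$
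\begin{equation}\label{long}
\int_{w_2\in\mathcal I}\delta(\psi(w))\Og_i(w)\dd w\ls k^{1/6-\vep}.
\end{equation}

We call the terms $I_\nu(\Og_i,\Og_{i+1})(v)$ with $v\in\sigma^iV$ \emph{exceptional}. This includes the term $I_0(\Og_{i+1},\Og_i)(v)=I_0(\Og_i,\Og_{i+1})(v)$.

\begin{lemma}\label{L2}
Every non-exceptional term satisfies $I_\nu(\Og_i,\Og_j)(v)\ls1$, uniformly in $v\in\bR$. For $v\in\sigma^iV$ and $0\le\theta\le3\vep$,
\begin{equation}\label{exc}
I_\nu(\Og_i,\rho^{-\theta}\Og_{i+1})(v)\ls\rho(v)^{-(3\vep+\theta)/2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{size}, the left side of \eqref{exc} is bounded by a multiple of the sum of $h^{-\vep}k^{-\vep-\theta}\kappa^\gamma\min\{1,h/\rho(v)\}^\gamma$ over dyadic $h,k$. Since $k^{-1}\le(h\kappa)^{-1/2}$, this gives \eqref{exc}. For the first assertion we use the rotation $\sigma$ and distinguish two cases.

\emph{Equal or opposite vertices.} We may assume that both long axes have direction $e_1$. Write $\psi_\nu=\sum_la_lb_l$, where $a=w-v$ and $b=u-v-\nu a$. Each map $(w_l,u_l)\mapsto(a_l,b_l)$ preserves area and takes its values in a unit square. For any unit square $\mathcal S$ with sides parallel to the axes,
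$$\iint_{\mathcal S}\delta(xy+c)\dd x\dd y\ls1+\log_+(1/|c|).$$
To see this, integrate first in $y$ where $|x|\ge|y|$, and first in $x$ elsewhere. We apply this inequality in $(w_1,u_1)$ with $c=a_2b_2+a_3b_3$. The same inequality, used in $(w_2,u_2)$, shows that the set $\{|c|\le\tau\}$ has measure $\ls\tau\log(1/\tau)$ in the four remaining variables, for $\tau\le1/2$. So $\log_+(1/|c|)$ is bounded in every $L^p$ with $p<\infty$, uniformly in $v$. H\"older's inequality and the above majorant finish this case.

\emph{Adjacent vertices.} Let $w\in U_0$ and $u\in U_1$. The phases to consider are $\psi_0$, $\psi_1=(w-v)\cdot(u-w)$, and $\psi_2=(u-v)\cdot(w-u)$. The last one belongs to $I_1(\Og_1,\Og_0)$.

If $|v_1|\ge1/10$, then $|\partial_{w_1}\psi|\gtrsim1$ for all three phases, and we use \eqref{long}. If $|v_2|\ge1/10$, then $|\partial_{w_2}\psi|\gtrsim1$ and $|\partial_{u_2}\psi|\gtrsim1$. The region $\rho(w)\asymp h$, $\rho(u)\asymp k$ then contributes $\ls(hk)^{-\vep}\min\{h,k\}^{2/3}$, which is summable over dyadic $h,k$.

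Finally let $|v_1|,|v_2|\le1/10$. Then $\psi_1=0$ forces $|v_3|\le1/10$, $\psi_2=0$ forces $|v_3-1|\le1/10$, and $\psi_0=0$ forces one of these two conditions. The first alternative is the exceptional case. In the second, $|\partial_{u_3}\psi_0|$ and $|\partial_{u_3}\psi_2|$ are at least $1/2$, and we use \eqref{long} on $U_1$.
\end{proof}

The last lemma of this section controls the source term $S[f]$.

\begin{lemma}\label{L3}
Let $W_i:(0,1]\to[1,\infty)$ satisfy, for some $\Lambda$ and all $r,r'\in(0,1]$,
\begin{equation}\label{Wcond}
W_i(1)\le\Lambda,\qquad W_i(r')\le\Lambda W_i(r)(1+r/r')^q,\qquad W_{i-1}(r^2)\le\Lambda r^{-8/5}W_i(r).
\end{equation}
Put $W=W_i(\rho_i)$ on $U_i$, and $W=1$ outside $U:=\bigcup U_i$. If $Z\ge1$ and $0\le F\le\min\{\Og,ZW\}$, then for every $v$ which is not a vertex
$$\int F'F_*'F_*M_*\dd\mu\ls_\Lambda Z\la v\ra W(v).$$
In particular, taking $W_i(r)=r^{-q}$, the integral is $\ls\la v\ra\Og(v)$ whenever $0\le F\le\Og$.
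\end{lemma}

\begin{proof}
Let $r=\rho(v)$. For $v\in V$ we have $r\asymp[v]$, $W(v)\asymp_\Lambda W_0(r)$ and
\begin{equation}\label{same}
F(w)\ls_\Lambda ZW(v)\big(1+r^q\Og(w)\big)\qquad\forall\,w\in U_0 .
\end{equation}
Outside $U$ we have $F\ls1$. By \eqref{mixed}, the region where at most one of $v',v_*',v_*$ lies in $U$ contributes $O(\la v\ra)$. Where exactly two of them lie in $U$, we apply Lemma \ref{L2}. For an exceptional term we may assume that $i=0$, and we use \eqref{same}, \eqref{mixed} and \eqref{exc}.

Now let all three points lie in $U$. Since $(v'-v_*)\cdot(v_*'-v_*)=0$, the same relation holds for the nearest vertices. Up to a power of $\sigma$ and the exchange of $a$ and $b$, there are two cases. In both of them $v=v'+v_*'-v_*$ satisfies $|v|<1/100$.

\emph{Case 1: $v'\in U_0$ and $v_*',v_*\in U_j$.} We use \eqref{same} at $v'$. Let $c>0$ be a small absolute constant. The region $\rho(v')\ge cr$ contributes $\ls_\Lambda ZW(v)I_1(\Og_j,\Og_j)(v)\ls ZW(v)$. It remains to prove that
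$$X:=\int_{\rho(v')<cr}\Og_0(v')\Og_j(v_*')\Og_j(v_*)\dd\mu\ls r^{-q}.$$
In this region the vector $a=v'-v=v_*-v_*'$ satisfies $[a]\gtrsim r$. Let $k\ge k'$ be the larger and the smaller of $\rho(v_*')$ and $\rho(v_*)$.

If $j=0$ or $2$, then $r\ls[a]\ls k$. Hence $X\ls r^{-q}\sum_\nu I_\nu(\Og_0,\Og_j)(v)\ls r^{-q}$.

If $j=1$, then $|a_1|\le2k$, $|a_2|\le2k^{2/3}$, $|b_2|\ls k^{2/3}+r^{2/3}$ and $b_3\ge1/2$. From $a\cdot b=0$ we get $r\ls[a]\ls k+k^{2/3}r^{2/3}$, and therefore $k\gtrsim r$. So $k^{-q}\ls r^{-q+3\vep}(k')^{-3\vep}$, and \eqref{exc} with $\theta=3\vep$ gives $X\ls r^{-q}$.

If $j=3$, then $r\ls|a|\ls k^{1/2}$ and $|v_2'-v_2|\le2k^{2/3}$. Restrict $k$ to a dyadic interval. One of the last two factors in $X$ is $O(k^{-q})$. The other is evaluated at a point $u\in U_3$ with $\rho(u)\le k$. For the pair $(w,u)=(v',u)$ we have $|\partial_{w_1}\psi_\nu|\ge1/2$. By \eqref{long} in $w$ and \eqref{Newton} in $u$, the contribution is $\ls k^{-q}k^{1/6-\vep}k^{2/3-\vep}=k^{-2/3-3\vep}$. Summing over $k\gtrsim r^2$, we get $X\ls r^{-4/3-6\vep}\le r^{-q}$.

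\emph{Case 2: $v'\in U_1$, $v_*\in U_2$ and $v_*'\in U_3$.} Let $k$ be the largest of the three values of $\rho$, restricted to a dyadic interval. Then $r\ls|v|\ls k^{1/2}$. Any two of the three points can serve as integration variables, with the phase
$$(v'-v)\cdot(v_*'-v),\qquad(v'-v)\cdot(v_*-v')\qquad\hbox{or}\qquad(v_*'-v)\cdot(v_*-v_*').$$
Differentiate these phases in the third coordinate of $v_*'$, of $v'$ and of $v_*'$, respectively. Each derivative is taken along a long axis and has modulus at least $1/2$. We bound the factor with the largest $\rho$ by $O(k^{-q})$, and apply \eqref{long} and \eqref{Newton} to the other two. Thus the integral of $\Og'\Og_*'\Og_*$ over this region is $\ls k^{-q}k^{5/6-2\vep}$. On the other hand \eqref{Wcond} gives
$$F(v_*')\ls_\Lambda ZW_3(k)k^q\Og(v_*'),\qquad W_3(k)\ls_\Lambda k^{-4/5}W_0(k^{1/2})\ls_\Lambda k^{-4/5}W(v).$$
So the region contributes $\ls_\Lambda ZW(v)k^{1/30-2\vep}$, which is summable over dyadic $k$.
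\end{proof}

\section{Initial Data and A Priori Estimates}

There are two parameters. First $s$ is chosen large, depending on $\Phi,K,\beta$. Then an integer $N\equiv2\pmod 4$ is chosen large, depending also on $s$ and $\delta_0$. Put
$$\ld=e^{-s},\qquad h_n=\ld^n,\qquad R=s^{5/4},\qquad Z=N^2,\qquad T_0=s^2/Z^2 .$$
For integers $j,n\ge0$ let
$$n_j=N+4j,\qquad m_j=n_j/2,\qquad{\sf j}(n)=\min\{j\ge0:\ n_j\ge n\},\qquad\iota(j)={\sf j}(m_j).$$
The numbers $m_j$ are odd, so they differ from all the $n_l$. Since $\iota(j)=\lceil j/2-N/8\rceil_+$,
\begin{equation}\label{iota}
\iota(j)\le(j/2-1)_+,\qquad0\le\iota(j)-\iota(l)\le(j-l+1)/2\quad(l\le j).
\end{equation}
Fix once and for all a function $0\le\chi\in C_c^\infty((\frac34,1)\times(-1,1)^2)$ with $\chi(\frac78,0,0)>0$. Define
$$\vp_n^0(v)=s^2h_n^{-3/2}\chi\Big(\frac{v_1}{h_n^{1/2}},\frac{sv_2}{h_n^{2/3}},\frac{s^2v_3}{h_n}\Big),\qquad\vp_n^i=\vp_n^0\circ\sigma^{-i}.$$
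The packet $\vp^i_n$ is supported in the shell $D^i_n=\{h_{n+1}<\rho_i\le h_n\}$, and $\rho_i\ge h_n/2$ on its support.

\begin{lemma}\label{L4}
Let $n=2m\ge2$. Then $I_0(\vp^0_n,\vp^1_m)(0)\asymp1$ and $I_1(\vp^0_n,\vp^1_m)(0)=0$. On ${\rm supp}\,\vp^0_n$ we have $I_\nu(\vp^0_n,\vp^1_m)\ls s^{-2}$ for $\nu=0,1$.
\end{lemma}

\begin{proof}
Let $h=h_n$ and $k=h_m=h^{1/2}$. We parametrize the two supports by $x,y\in{\rm supp}\,\chi$:
$$w=(h^{1/2}x_1,\ s^{-1}h^{2/3}x_2,\ s^{-2}hx_3),\qquad u=(-s^{-2}ky_3,\ s^{-1}k^{2/3}y_2,\ 1+k^{1/2}y_1).$$
Then $\vp_n^0(w)\vp_m^1(u)\dd w\dd u=s^{-2}h\chi(x)\chi(y)\dd x\dd y$, and
$$w\cdot u=s^{-2}h\big((1+k^{1/2}y_1)x_3+x_2y_2-x_1y_3\big).$$
Integration in $x_3$ gives the first assertion. The second holds because $|w|^2\ge h/2>w\cdot u$. If $v\in{\rm supp}\,\vp^0_n$, then $\partial_{w_1}\psi_0=u_1-v_1$ and $\partial_{w_1}\psi_1=u_1+v_1-2w_1$ are both at most $-h^{1/2}/4$ for $3/4\le x_1\le1$. So $\partial_{x_1}\psi_\nu\le-h/4$, which gives the last assertion.
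\end{proof}

For a family $\vt=(\vt^i_j)_{0\le i\le3,\,j\ge0}$ of numbers in $[1,R]$ we define the initial datum
\begin{equation}\label{data}
f_0=g+Z\sum_{i=0}^3\sum_{j\ge0}\Big(\ld^{6j}\vp^i_{n_j}+\vt^i_j\ld^{6\iota(j)}\vp^{i+1}_{m_j}\Big).
\end{equation}
The packets have disjoint supports. We have
\begin{equation}\label{W0}
1\le\ld^{6{\sf j}(n)}h_n^{-3/2}\le h_N^{-3/2},\qquad\ld^{6{\sf j}(n)}h_n^{-3/2}\asymp_sh_{\min\{n,N\}}^{-3/2}.
\end{equation}
So $f_0$ is bounded, uniformly in $\vt$. Let $f$ and $T^*$ be given by Proposition \ref{local}. For $n,m\ge1$ and $j\ge0$ define
\begin{gather*}
A^i_{n,m}=2\Phi(0,1)\,(I_0-I_1)\big(f\one_{D^i_n},f\one_{D^{i+1}_m}\big),\qquad A^i_j=\sum_{n_j\le\min\{n,2m\}<n_{j+1}}A^i_{n,m},\\
\Gm^i_j(t)=\int_0^tA^i_j(p_i,\tau)\dd\tau,\qquad z^i_j=\exp\sum_{l<j}(\Gm^i_l-6s),\qquad Y^i_j=\vt^i_jz^{i+1}_{\iota(j)},\qquad x^i_j=Z^2z^i_jY^i_j .
\end{gather*}
We shall see that, up to bounded factors, $Zz^i_j$ and $ZY^i_j$ are the amplitudes at time $t$ of the two packets with index $(i,j)$ in \eqref{data}, and that $x^i_j$ is the growth rate which they produce at $p_i$.

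By \eqref{size}, $|A^i_{n,m}(p_i,t)|\ls\|f(t)\|_{L^\infty}^2(h_nh_m)^{3/2}$. Thus $\Gm^i_j\in C^1([0,T^*))$, and the series $\sum_j|\dot\Gm^i_j|$ converges uniformly on compact time intervals. If $\vt^k\to\vt$ coordinatewise, then by Proposition \ref{local}(c) the corresponding functions $\Gm^i_j$ converge, uniformly in $j$ and on compact subintervals of $[0,T^*)$.

Put $\overline\Gm=6s+\log R$. We call a time $t\in[0,T^*)$ \emph{admissible} if $t\le T_0$ and $\Gm^i_j(\tau)\le\overline\Gm$ for all $i,j$ and all $\tau\le t$. At admissible times
\begin{equation}\label{ratio}
z^i_0=1,\qquad z^i_{j+1}\le Rz^i_j .
\end{equation}
Finally let $W_i(r,t)=z^i_{{\sf j}(n)}(t)h_n^{-3/2}$ for $h_{n+1}<r\le h_n$, $n\ge0$. Let $W(v,t)$ be the associated function of Lemma \ref{L3}.

\begin{proposition}\label{apriori}
For every $\vt$ and at every admissible time, with constants independent of $\vt$ and $N$,
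\begin{gather}
\dot\Gm^i_j\asymp x^i_j,\label{P1}\\
\Big|\Theta-\sum_{l<{\sf j}(n)}\Gm^i_l\Big|\le1\quad\hbox{on the support of each packet $\vp^i_n$ in \eqref{data}},\label{P2}\\
f\ls_sM_t\min\{\Og,ZW\}.\label{P3}
\end{gather}
\end{proposition}

\begin{proof}
Write $f=f^\sharp+f^\flat$, where $f^\sharp=(f_0-g)e^\Theta$. By \eqref{Duh}, $f^\flat\ge0$. Let $t$ be admissible, and assume that on $[0,t]$ we have \eqref{P2} and
\begin{equation}\label{B2}
f^\flat(v,\tau)\le4Ke^{s^6}W(v,\tau)M_\tau(v)
\end{equation}
away from the vertices. We shall deduce \eqref{P1} and \eqref{P3}, and we shall recover \eqref{P2} and \eqref{B2} with their right sides halved. The halved bounds hold at $t=0$. The proposition then follows by continuity in time, in view of \eqref{tcont}, \eqref{Lip} and the local boundedness of $\sum_j|\dot\Gm^i_j|$.

{\bf Step 1.} \emph{Pointwise bounds.} By \eqref{P2},
\begin{equation}\label{sharp}
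f^\sharp\asymp Zz^i_j\vp^i_{n_j}\ \hbox{ on }D^i_{n_j},\qquad f^\sharp\asymp ZY^i_j\vp^{i+1}_{m_j}\ \hbox{ on }D^{i+1}_{m_j},
\end{equation}
and $f^\sharp=0$ elsewhere. Hence $f\ls s^4ZW$ for large $N$. By \eqref{ratio}, $z^i_{{\sf j}(n)}\le R^n\le h_n^{-\vep/2}$. Packets occur only for $n\ge N/2$, and for these $n$ we have $s^4Z\le h_n^{-\vep/2}$. Together with \eqref{B2} this proves \eqref{P3}.

{\bf Step 2.} \emph{The rates $A^i_j$.} We take $i=0$ and omit this superscript. Let $v\in V$ and $r=[v]$. We claim that
\begin{equation}\label{Aj}
|A_j(v)|\ls s^4x_j\min\{1,h_{n_j}/r\}^{\gamma/8},\qquad|A_j(v)-A_j(0)|\ls s^4x_j\min\{1,r/h_{n_j}\}^{\gamma/8}.
\end{equation}
The \emph{principal part} of $A_j$ is $A_{n_j,m_j}$ with $f$ replaced by $f^\sharp$ in both arguments. It satisfies \eqref{Aj} by \eqref{sharp} and Lemma \ref{L1}.

Consider any pair $(n,m)$ in the sum $A_j$, and let $\ell=|n-2m|$, so that $\kappa=\ld^\ell$ in Lemma \ref{L1}. There are at most eight pairs for each $\ell$. We have ${\sf j}(n)\le j+1+\ell$ and ${\sf j}(m)\le\iota(j)+1+\ell$. If $\ell\ge1$, then $\ld^{4\ell}h_{n_j}\le h_n\le h_{n_j}$. So Step 1, \eqref{ratio} and Lemma \ref{L1} show that $A_{n,m}$ satisfies \eqref{Aj} with $s^4$ replaced by $s^8R^{2+2\ell}\ld^{\gamma\ell/2}$.

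If $\ell=0$, the pair is $(n_j,m_j)$ or $(n_j+2,m_j+1)$. The shell $D_{n_j+2}$ contains no packet, because $n_j+2$ is a multiple of 4. Hence every term other than the principal part has a factor $f^\flat$, and it satisfies \eqref{Aj} with $s^4$ replaced by $O_s(1/Z)$.

Altogether, $A_j$ minus its principal part satisfies \eqref{Aj} with $s^{-2}$ in place of $s^4$. This proves the claim. By \eqref{sharp} and Lemma \ref{L4}, it also proves
\begin{equation}\label{self}
A_j(0)\asymp x_j,\qquad|A_j|\ls s^{-2}x_j\quad\hbox{on }{\rm supp}\,\vp_{n_j}.
\end{equation}
Thus \eqref{P1} holds. In particular $\Gm^i_j,z^i_j,x^i_j$ are non-decreasing in time, and
\begin{equation}\label{intx}
\int_0^tx^i_j\dd\tau\ls s,\qquad0\le\Gm^i_j\ls T_0x^i_j\le s^2R\,z^i_jz^{i+1}_{\iota(j)}.
\end{equation}

{\bf Step 3.} \emph{The exponent $\Theta$.} Let $0<r=[v]\le\ld$. Outside $\bigcup E_i(\ld)$ we have $f\ls_sM$. By \eqref{P3}, \eqref{mixed} and Lemma \ref{L2}, all parts of $A[f](v)$ are $O_s(1)$, except the exceptional interactions between $E_0(\ld)$ and $E_1(\ld)$. In these we replace $\Phi$ by $\Phi(0,1)$. On $D^0_n\times D^1_m$, with $h=h_n$ and $k=h_m$, Assumption \ref{assp} gives $|\Phi-\Phi(0,1)|\ls(h+k+r)^\gamma$. By \eqref{P3} and \eqref{size}, and since $(h\kappa)^{1/2}\le k\le(h/\kappa)^{1/2}$, the resulting error is
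$$\ls_s(hk)^{-\vep}(h+k+r)^\gamma\kappa^\gamma\min\{1,h/r\}^\gamma\ls(h\kappa)^{\gamma/4}.$$
This is summable in $n,m$. Hence $A[f](v)=\sum_{n,m}A_{n,m}(v)+O_s(1)$.

The pairs with $\min\{n,2m\}<N$ belong to no $A_j$. They satisfy ${\sf j}(n),{\sf j}(m)\le\ell=|n-2m|$, and there are at most $2N$ of them for each $\ell$. By \eqref{size}, their terms with a factor $f^\flat$ add up to $O_s(NZ)$. A term with two factors $f^\sharp$ has $n<N\le2m$. These terms add up to
$$O\Big(s^8Z^2\sum_{\ell\ge1}\ell\,(R^2\ld^\gamma)^\ell\Big)=O(s^{-3}Z^2).$$
Since $t\le s^2/Z^2$ and $Z=N^2$, we conclude that for $v\in D_n$
$$\Theta(v,t)-\sum_{l<{\sf j}(n)}\Gm_l(t)=\sum_{n_l<n}\int_0^t\big(A_l(v)-A_l(0)\big)\dd\tau+\sum_{n_l\ge n}\int_0^tA_l(v)\dd\tau+O(1/s).$$
By \eqref{Aj} and \eqref{intx}, the right side is $O(s^5)$.

Now let $v$ lie in the support of a packet $\vp_n$, so that $r\asymp h_n$. The terms with $n_l\ne n$ add up to $O(s^5\ld^{\gamma/8})$. The term with $n_l=n$, if there is one, is $O(1/s)$ by \eqref{self}. The other vertices and the earlier times are treated in the same way. So \eqref{P2} holds with $1/2$ on the right. Moreover, on all shells $D^i_n$ with $n\ge1$,
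\begin{equation}\label{prop}
e^{\Theta(v,t)-\Theta(v,\tau)}\le e^{s^6}\,W(v,t)/W(v,\tau)\qquad(0\le\tau\le t).
\end{equation}

{\bf Step 4.} \emph{The weights satisfy \eqref{Wcond} with $\Lambda=O_s(1)$.} By \eqref{W0} and $\Gm^i_j\ge0$, we have $W_i\ge1$, and $W_i(r')\ls_sW_i(r)$ for $r'\ge r$. By \eqref{ratio}, $W_i$ grows at most by the factor $R\ld^{-3/2}\le\ld^{-q}$ from one shell to the next. This gives the first two conditions in \eqref{Wcond}.

The third condition is clear for $r\ge h_{N/2}$. For smaller $r$ it suffices to check it at $r=h_{m_j}$, where it follows from
\begin{equation}\label{lag}
y_j:=z^i_j/z^{i+1}_{\iota(j)}\le e^{7s}h_{m_j}^{-1/10}.
\end{equation}
We prove \eqref{lag} by induction. We have $y_0=1$ and $y_{j+1}\le e^{\Gm^i_j}y_j$. If $y_j\le h_{m_j}^{-1/10}$, we use $\Gm^i_j\le7s$. Otherwise $z^{i+1}_{\iota(j)}\le R^jh_{m_j}^{1/10}$, and \eqref{intx} gives $\Gm^i_j\ls s^2R^{2j+1}h_{m_j}^{1/10}$. Then $\Gm^i_j\le1$, and so $y_{j+1}\le\ld^{-1/5}y_j$. In both cases \eqref{lag} holds for $j+1$.

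{\bf Step 5.} \emph{The remainder.} By \eqref{P3}, Lemma \ref{L3} applies to $F=c_s(1+f/M_\tau)$ with a small constant $c_s>0$. Using \eqref{Gauss} we obtain
$$S[f(\tau)](v)\ls_s\la v\ra M_\tau(v)\min\{\Og(v),ZW(v,\tau)\}.$$
On the shells, \eqref{Duh} and \eqref{prop} now give
$$f^\flat(v,t)\le e^{s^6}\big(K+O_s(ZT_0)\big)W(v,t)M_t(v).$$
Outside $\bigcup E_i(\ld)$ we have $W=1$ and $A[f]\le S[f]\ls_s\la v\ra M_\tau\ls1$. There \eqref{Duh} and \eqref{Gauss} give $f^\flat\le2(K+O_s(\sqrt{T_0}))M_t$. Both $ZT_0$ and $T_0$ tend to zero as $N\to\infty$. So \eqref{B2} holds with $2K$ in place of $4K$.
\end{proof}

\section{Blow-up in Finite Time}

The exponent $\Gm^i_0$ grows at a rate $\gtrsim Z^2$, so the time $T_0$ is never admissible. We shall choose $\vt$ so that no $\Gm^i_j$ can be the first to exceed $\overline\Gm$. The solution must then cease to exist. The following lemma contains the necessary information on \eqref{P1}. It is essential here that the constants in \eqref{P1} do not depend on $s$.

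\begin{lemma}\label{L5}
Suppose that $\Gm^i_J\ge s$ at an admissible time $t$. Then at that time
$$\Gm^i_0\ge s,\qquad x^i_j\ge c\,s\,x^i_{j-1}\quad(1\le j\le J),\qquad x^i_{J+1}\ls s\,x^i_J,$$
where $c>0$ is independent of $s,N,\vt$.
\end{lemma}

\begin{proof}
We omit the superscript $i$. For $j\ge1$ we have
\begin{equation}\label{xr}
x_j/x_{j-1}=e^{\Gm_{j-1}-6s}\,Y_j/Y_{j-1}.
\end{equation}
The ratio $Y_j/Y_{j-1}$ is non-decreasing in time and is at most $R^2$. By \eqref{P1},
$$\Gm_j(t)\ls\int_0^t\frac{Y_j}{Y_{j-1}}e^{\Gm_{j-1}-6s}\,\dot\Gm_{j-1}\dd\tau\le\frac{x_j(t)}{x_{j-1}(t)}.$$
So $\Gm_j\ge s$ implies $x_j\ge csx_{j-1}$. By \eqref{xr} it then implies $e^{\Gm_{j-1}-6s}\ge csR^{-2}$, and hence $\Gm_{j-1}\ge s$. Descending induction gives the first two assertions.

They imply that $\sum_{l\le J}x_l(t)\le2x_J(t)$ and $x_J(t)\ge Z^2(cs)^J$. On the other hand, \eqref{ratio} and \eqref{iota} give $x^{i+1}_l\le Z^2R^{1+3l/2}$, and $l<\iota(J+1)$ implies $l\le(J-3)/2$. Since $R^{3/4}=s^{15/16}\le cs$,
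$$\sum_{l<\iota(J+1)}x^{i+1}_l(t)\ls Z^2R^{3J/4}\le x_J(t).$$
All the rates are non-decreasing in time. Therefore, on $[0,t]$,
$$\frac{\rm d}{{\rm d}\tau}\log x_{J+1}=\sum_{l\le J}\dot\Gm_l+\sum_{l<\iota(J+1)}\dot\Gm^{i+1}_l\ls x_J(t).$$
We multiply by $x_{J+1}(\tau)$ and integrate. By \eqref{intx}, and since $x_{J+1}(0)\le Z^2R\ld^6\le x_J(t)$, we get $x_{J+1}(t)\ls s\,x_J(t)$.
\end{proof}

\begin{proposition}\label{select}
There is a family $\vt$ for which every $t\in[0,T^*)$ is admissible.
\end{proposition}

\begin{proof}
Put $L=s^{1/8}$. Let $\mathcal K$ be the set of families $\vt$ with entries in $[1,R]$ and $\sum_i\vt^i_0=L$. It is convex, and it is compact and metrizable in the product topology. Suppose that the proposition is false. Then each $\vt\in\mathcal K$ has a largest admissible time $\bar t=\bar t(\vt)<T^*$.

{\bf Step 1.} \emph{A fixed point.} By \eqref{P1}, $Z^2\bar t\ls\Gm^i_0(\bar t)\le7s$, so $\bar t<T_0$. Recall that $\Gm^i_j\to0$ as $j\to\infty$, locally uniformly in time. It follows that $\max_{i,j}\Gm^i_j(\bar t)=\overline\Gm$. By \eqref{P1}, this maximum is smaller than $\overline\Gm$ before $\bar t$, and larger than $\overline\Gm$ immediately after $\bar t$. Hence $\bar t$, $\Gm^i_j(\bar t)$ and
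$$\Delta_i:=\overline\Gm-\max_j\Gm^i_j(\bar t)\ge0$$
are continuous functions of $\vt$. In the rest of the proof all quantities are evaluated at $\bar t$. Put $\bar z^i_j=\max_{l\le j}z^i_l$ and $\Delta=\sum_i\Delta_i$. The formulas
$$\widetilde\vt^i_0=1+(L-4)\frac{\vt^i_0-1+\Delta_i}{L-4+\Delta},\qquad\widetilde\vt^i_j=\min\big\{R,\ \bar z^{i+1}_{\iota(j)}/z^{i+1}_{\iota(j)}\big\}\quad(j\ge1)$$
define a continuous map $\vt\mapsto\widetilde\vt$ of $\mathcal K$ into itself. By the Schauder-Tychonoff theorem it has a fixed point $\vt$, which we now consider.

{\bf Step 2.} \emph{All four vertices reach the threshold.} At the fixed point, $(\vt^i_0-1)\Delta=(L-4)\Delta_i$. Suppose that $\Delta>0$. There is an $i$ with $\Delta_i=0$, and for this $i$ we get $\vt^i_0=1$. So $x^i_0\equiv Z^2$, and Lemma \ref{L5} gives $s\le\Gm^i_0\ls Z^2\bar t$. There is also an $i'$ with $\vt^{i'}_0\ge L/4$, and then $LZ^2\bar t\ls\Gm^{i'}_0\le7s$. Thus $L\ls1$, which is false for large $s$. Hence $\Delta=0$, and for each $i$ there is an index $J_i$ with $\Gm^i_{J_i}=\overline\Gm$.

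{\bf Step 3.} \emph{The contradiction.} At the fixed point, $1\le Y^i_0\le L$ and
\begin{equation}\label{Yfix}
Y^i_j=\min\big\{Rz^{i+1}_{\iota(j)},\ \bar z^{i+1}_{\iota(j)}\big\}\qquad(j\ge1).
\end{equation}
The right side of \eqref{Yfix} equals $1$ for $j=0$. By \eqref{ratio}, it grows at most by the factor $R$ when $\iota(j)$ increases by one. So \eqref{iota} gives $Y^i_j/Y^i_l\le R^{(j-l+1)/2}$ for $l<j$. By Lemma \ref{L5}, for $l<j\le J_i$,
$$\frac{z^i_j}{z^i_l}=\frac{x^i_j}{x^i_l}\cdot\frac{Y^i_l}{Y^i_j}\ge(cs)^{j-l}R^{-(j-l+1)/2}\ge\frac1R .$$
In other words, $\bar z^i_j\le Rz^i_j$ for all $j\le J_i$.

Choose $i$ so that $J=J_i$ is the smallest of the four indices. Then $\iota(J+1)\le J\le J_{i+1}$, and \eqref{Yfix} gives $Y^i_{J+1}=\bar z^{i+1}_{\iota(J+1)}\ge Y^i_J/L$. By \eqref{xr},
$$x^i_{J+1}/x^i_J=R\,Y^i_{J+1}/Y^i_J\ge R/L=s^{9/8}.$$
For large $s$ this contradicts the last assertion of Lemma \ref{L5}.
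\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.} Take $f_0$ as in \eqref{data}, with $\vt$ from Proposition \ref{select}. Then $0<T^*\le T_0<\min\{1,\delta_0\}$ for large $N$, and Proposition \ref{apriori} holds on all of $[0,T^*)$. Part (iii) follows from \eqref{P3} and \eqref{Newton}.

The function $f_0-g$ is smooth away from the vertices and is supported in $\bigcup E_i(h_{N/2})$. It is $\ls_s\Og$, so its $L^{4/3}$ norm tends to zero as $N\to\infty$. By \eqref{W0}, the term of \eqref{data} supported in $D^i_n$ has squared $H^1$ norm $\ls_{s,N}h_n^{13/6}h_n^{-2}$, and these numbers are summable. This proves (i).

Existence, uniqueness and conservation in (ii) are given by Proposition \ref{local}. Since $T^*<1$, that proposition also gives $\|f(t)\|_t\to\infty$. Denote by $\Gm^i_j(T^*)$ and $z^i_j(T^*)$ the monotone limits as $t\uparrow T^*$. By \eqref{P3} and \eqref{W0},
$$\|f(t)\|_t\ls_{s,N}\max_i\,\exp\sum_j\Gm^i_j(T^*).$$
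So $\sum_j\Gm^i_j(T^*)=\infty$ for at least one $i$. If this series converges at the vertex $i+1$, then $z^{i+1}_{\iota(j)}(T^*)\le C\ld^{3j}$ with $C$ independent of $j$. By \eqref{intx} and \eqref{ratio}, the series then converges at the vertex $i$ too. Hence it diverges at all four vertices.

Fix $i$. By \eqref{intx}, $\Gm^i_j\ls s^2R^{j+1}z^i_j$. So $z^i_j(T^*)\ge(2R)^{-j}$ for infinitely many $j$. For these $j$, \eqref{sharp} gives
$$\liminf_{t\uparrow T^*}\|f(t)\|_{L^{3/2}(D^i_{n_j})}\gtrsim_s(2R)^{-j}h_{n_j}^{-3/2}h_{n_j}^{13/9}=(2R)^{-j}h_{n_j}^{-1/18}.$$
The right side tends to infinity with $j$, which proves \eqref{blow}. A bounded solution on $[0,T^*]$ would coincide with $f$ on $[0,T^*)$ by Proposition \ref{local}(b), so there is none. \hfill$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.} Nonnegative bounded functions of compact support are dense in the nonnegative cone of $L^1_2$. So (a) follows from Theorem \ref{main}.

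For (b), take $g=0$ and let $f$ be the solution constructed above. Let $f_0^k$ be the part of the sum \eqref{data} with $j\le k$. These data are smooth and uniformly bounded, and they satisfy the hypotheses of Proposition \ref{local}(c). So for each $t<T^*$ the solutions $f^k$ exist on $[0,t]$ when $k$ is large, and $\liminf_k\|f^k(t)\|_{L^\infty}\ge\|f(t)\|_{L^\infty}$. We let $t\uparrow T^*$ and pass to a diagonal subsequence. \hfill$\Box$

\end{document}
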